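\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\al}{\alpha}
\newcommand{\IC}{\operatorname{IC}}
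\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Montonen--Olive duality for the cohomology of monopole spaces]
{Montonen--Olive duality for the cohomology\\ of the spaces of monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a simple complex Lie group. The moduli space of $\bG$-monopoles
of charge $\al$ carries a rank one local system for each root of unity
$\zeta$. We prove that the cohomology of these local systems obeys the
Montonen--Olive duality in all degrees. It vanishes unless $\al$ is suitably
divisible by the order of $\zeta$, and otherwise it equals the untwisted
cohomology for the divided charge, the group being $\bG$ or its Langlands
dual. For $SL_2$ this is a theorem of Segal and Selby. We prove the same
duality for the intersection cohomology of the Coulomb branch of any
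unframed quiver without loops, that is, for all symmetric Kac--Moody
algebras. In every case both sides are computed as Lie algebra cohomology.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $\bG$ be a simple simply connected complex group with simple coroots
$\al_i$, $i\in I$, and let $\al=\sum a_i\al_i\in\N[I]$. The space $\cM^\al$ of
based maps $\PP^1\to\bG/\bB$ of degree $\al$ is the moduli space of
$\bG$-monopoles of charge $\al$ \cite{J}. It is a symplectic manifold of
dimension $2|\al|$ \cite{FKMM}, and it has a distinguished invertible function
$F_\al$ \cite{BDF}. For $SL_2$ a based map is a fraction, and $F_\al$ is the
resultant of its numerator and denominator.

Let $\zeta=\exp(2\pi\sqrt{-1}\,n/\ell)$ have order $\ell$. Let $\cL_\zeta$ be the
pull-back under $F_\al$ of the local system on $\C^*$ with monodromy $\zeta$.
Forms with values in $\cL_\zeta$ describe dyons whose electric charge is
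$n/\ell$ times their magnetic charge. The Montonen--Olive duality
\cite{MO,Se,AKS} relates such dyons to pure monopoles of smaller charge. For
$SL_2$, Segal and Selby \cite{SS} computed the cohomology of $\cL_\zeta$ and
found that all of it behaves in this way. Our aim is to prove this for
every group, and also beyond finite type.

\subsection{}
We treat two cases together.
\begin{itemize}
\item[(G)] $\cM^\al$ is as above, and $(\,,)$ is the invariant form for which
short coroots have square $2$.
\item[(Q)] $I$ is the vertex set of a finite quiver without edge loops,
$(\al_i,\al_j)$ is its Cartan matrix, and $\cM^\al$ is the Coulomb branch
\cite{BFN1} of the unframed quiver gauge theory of dimension $\al$.
\end{itemize}
The two agree in types $ADE$ \cite{BFN2}. For other quivers $\cM^\al$ is
usually singular; the function $F_\al$ is recalled in \ref{quiver}. We put
$$IH^k_c(\cM^\al,\zeta)=H^k_c(\cM^\al,\IC\otimes\cL_\zeta),$$
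where $\IC$ is perverse. Thus degrees are counted from the middle, and in
the case (G) this group is $H_c^{k+2|\al|}(\cM^\al,\cL_\zeta)$. Set
$$d_i=(\al_i,\al_i)/2,\qquad \ell_i=\ell/\gcd(\ell,d_i),\qquad
\beta_i=\ell_i\al_i,\qquad \Lambda=\textstyle\sum_i\N\beta_i .$$

\begin{thm}\label{duality}
If $\al\notin\Lambda$, then $IH^\bullet_c(\cM^\al,\zeta)=0$. If
$\al=\sum\ell_ib_i\al_i$, then for all $k$
$$IH^k_c(\cM^\al,\zeta)\cong IH^k_c({}'\!\cM^{\sum b_i\al_i},1).$$
Here ${}'\!\cM$ is built from the Langlands dual root system if $\bG$ is not
simply laced and $\max_i d_i$ divides $\ell$. In all other cases ${}'\!\cM=\cM$.
\end{thm}

\subsection{}
We obtain this by computing both sides. Let $\fg_\ell$ be the Kac--Moody
algebra with simple roots $\beta_i$ and Cartan matrix
$2(\beta_i,\beta_j)/(\beta_i,\beta_i)$. Let $\fn_\ell$ be its positive nilpotent
subalgebra, and let $\fn_\ell^*$ be the graded dual with the coadjoint action.

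\begin{thm}\label{formula}
In both cases, for all $\al$, $\zeta$ and $k$,
$$IH^k_c(\cM^\al,\zeta)\cong\bigoplus_{m+2r=k}H^m(\fn_\ell,S^r\fn_\ell^*)_{-\al}.$$
\end{thm}

The right side is the cohomology of the finite-dimensional complex
$(\bigwedge\fn_\ell^*\otimes S\fn_\ell^*)_{-\al}$. In the exceptional case of
Theorem \ref{duality} we have $\ell_i=\ell/d_i$, and the Cartan matrix of
$\fg_\ell$ is the transpose of that of $\fg_1$. Otherwise $\ell_i=\ell$, and
the two matrices coincide. So Theorem \ref{formula} implies Theorem
\ref{duality}.

For $\al\ne0$, the \emph{strongly centred} space $Y^\al\subset\cM^\al$ is defined
by $F_\al=1$ and by the vanishing of the sum of the coordinates $x_p$ (see
\ref{properties}). Let $p^\al_\ell(t)$ be the Poincar\'e polynomial of the right
side of Theorem \ref{formula}, and let $\varphi$ be the Euler function.

\begin{cor}\label{centred}
$\sum_kt^k\dim IH^k_c(Y^\al)=(t+t^2)^{-1}\sum_{\ell\ge1}\varphi(\ell)\,p^\al_\ell(t)$.
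\end{cor}

For $SL_2$ and charge $a$ this gives $\varphi(\ell)$ classes in
$H^{2a-2a/\ell}(Y^\al)$ for every $\ell\mid a$, as in \cite{SS}. For $SL_3$ and
charge $(2,2)$ the ordinary Poincar\'e polynomial of $Y^\al$ is $1+t^3+2t^4$.
One of the two classes of degree $4$ is dual to the unit class of charge
$(1,1)$. We make no claim about square integrable harmonic forms.

\subsection{}
In the case (G) several ingredients have predecessors. The $\IC$ sheaves of
zastava spaces were computed in \cite{FFKM,BFGM}, and Lie algebras act on
their cohomology in \cite{FFKM,Br}. For $\zeta=1$ the complex of
Section \ref{laplacian} is a form of the Koszul complex of Braverman and
Gaitsgory \cite{BG} (see also \cite{R}), and the answer in Theorem
\ref{formula} is the one to be expected from \cite{ABG}. The algebra
$\fg_\ell$ is the metaplectic dual of \cite{FL}, and twisted sheaves on zastava
were studied by Lysenko \cite{L}. The case (G) of Theorem \ref{duality} should
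also be accessible through endoscopy for affine Hecke categories
\cite{DLYZ}. Untwisted results in affine types are in \cite{BFG,N}.

For a general quiver, affine Hecke categories are not available, and our
proof uses no form of the Satake equivalence. We extend
$\IC\otimes\cL_\zeta$ by zero to the zastava space and take its weight
filtration. The Poisson structure of \cite{FKMM} lets us determine the graded
pieces by factorization. They form the cochain complex of an unknown Lie
algebra. The function $\log F_\al$ gives a second operator on this complex,
whose commutator with the differential is an explicit scalar. This identity
determines the Lie algebra. It is modelled on Kostant's Laplacian \cite{Ko},
and the use of the logarithm of a boundary equation goes back to \cite{BB}.

\subsection{Notations}
Let $\A^\al$ be the space of $I$-colored divisors of degree $\al$ on $\A^1$. For
$\beta\ne0$ let $\Delta_\beta\cong\A^1$ consist of the divisors $\beta\cdot z$, and
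let $\delta_\beta=\C_{\Delta_\beta}[1]$. Sheaves have complex coefficients, and
functors are derived. Weights are those of mixed Hodge modules \cite{Sa}. This
theory applies because $\cL_\zeta$ is an isotypic summand of the direct image of
the constant sheaf from a cyclic cover. We omit Tate twists. Tensor products
and symmetric powers obey the Koszul sign rule.

\section{The zastava spaces}

\subsection{}\label{properties}
A colored point $p$ has a coordinate $x_p\in\A^1$ and a color in $I$. Put
$d_{ij}=\max(d_i,d_j)$. For points $p,q$ of colors $i,j$ we will choose a sign,
depending only on $i,j$, in
$$t(p,q)=t(q,p)=\pm(x_p-x_q)^{(\al_i,\al_j)/d_{ij}}.$$
For disjoint divisors put $R(D,D')=\prod_{p\in D,\,q\in D'}t(p,q)^{d_{ij}}$. Let
$T=(\C^*)^I$, let $\chi_\al(t)=\prod t_i^{d_ia_i}$, and let $T_\al$ be the identity
component of $\ker\chi_\al$. All the geometry that we need is collected here.

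\begin{pr}\label{geom}
There are irreducible affine varieties $Z^\al$ of dimension $2|\al|$, with
$F_\al\in\C[Z^\al]$ and $\cM^\al=\{F_\al\ne0\}$, having the following properties.

{\rm(a)} There is a map $\pi:Z^\al\to\A^\al$ with a section $s$. The torus $T$
acts along the fibers, $F_\al$ has character $\chi_\al$, and the diagonal
$\C^*\subset T$ contracts $Z^\al$ onto the section. Affine transformations of
$\A^1$ act on $Z^\al$, and $F_\al$ is invariant under translations and homogeneous
under dilations.

{\rm(b)} Over pairs of disjoint divisors there are equivariant, associative
and commutative factorization isomorphisms
$Z^{\beta+\gamma}\cong Z^\beta\times Z^\gamma$, under which
$F_{\beta+\gamma}=F_\beta F_\gamma R$.

{\rm(c)} The map $(\phi,D)\mapsto(\phi,s(D))$, defined by {\rm(b)} for disjoint
$\pi(\phi)$ and $D$, extends to a finite map
$\iota:Z^\gamma\times\A^\beta\to Z^{\gamma+\beta}$. These maps embed the varieties
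$\cM^\gamma\times\A^{\al-\gamma}$ as the strata of a stratification of $Z^\al$.

{\rm(d)} For $\phi\in\cM^\gamma$ and $D\in\A^{\al-\gamma}$, there is a vector field
on $Z^\al$ preserving $\{F_\al=0\}$ whose flow takes $\iota(\phi,D)$, at all small
nonzero times, to points $\iota(\phi',D)$ with $\pi(\phi')$ disjoint from $D$.

{\rm(e)} $H^k_c(\cM^\al\cap\pi^{-1}(D),\IC\otimes\cL_\zeta)=0$ for $k>0$ and all
$D$. If $\al=a\al_i\ne0$ and $D=\al\cdot0$, then the group with $k=0$ has
dimension $1$ when $\ell_i\mid a$, and is zero otherwise.

{\rm(f)} There is a constant $C$ such that $a_i\le C\sum_{j\ne i}a_j$ whenever
$\al\notin\N\al_i$ and $T_\al$ has a fixed point in $\cM^\al$.

{\rm(g)} If $\al\ne0$ and $(\al,\al_i)\le0$ for all $i$, then
$IH^1_c(\cM^\al,\zeta)=0$.
\end{pr}

\subsection{}
In the case (G), $Z^\al$ is the space of based quasimaps and $T$ is the adjoint
torus. For (a), (c), factorization, and the fact that the fibers of $\pi$ have
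dimension $|\al|$, see \cite{FM,BFGM}. By the main theorem of \cite{BDF}, parts
(2) and (3), $F_\al$ is a constant multiple of
$$\prod_p\eta_p^{d_i}\prod_{\{p,q\}}t(p,q)^{d_{ij}},$$
where $x_p,\eta_p$ are coordinates preserved by factorization. We choose any
signs making $t$ symmetric and take the constant to be $1$. This gives (b).

The vanishing in (e) follows from the dimension of the fibers. For
$\al=a\al_i$ the central fiber is the group of units of $\C[z]/z^a$, and $F_\al$
is a multiple of the $ad_i$-th power of the constant term. This gives the
rest of (e).

The support of $\pi(\phi)$ is the set where $\phi$ leaves the open cell
opposite to $\bB$. The unipotent radical of $\bB$ acts on $Z^\al$ preserving the
strata and the divisor $D$, and each of its orbits in $\bG/\bB$ meets this cell.
So a general element of its Lie algebra satisfies (d). A nonconstant based map
fixed by $T_\al$ lands in a root line, so its degree is a multiple of a coroot.
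This gives (f). Statement (g) is vacuous, as the form is positive definite.

\subsection{}\label{quiver}
We turn to the case (Q). Take a set of colored points with $a_i$ points of
color $i$, and variables $x_p,u_p$. If there are $n_{ij}$ arrows from $i$ to $j$,
put
$$\psi(p,q)=\frac{(x_q-x_p)^{n_{ij}}}{(x_p-x_q)^{\delta_{ij}}},\qquad
t(p,q)=\frac1{\psi(p,q)\psi(q,p)}.$$
For a subset $S$ of the points and for $g\in\C[\A^\gamma\times\A^{\al-\gamma}]$, put
$$m_S=\prod_{p\in S}u_p\prod_{p\in S,\ q\notin S}\psi(p,q),\qquad
\sM_\gamma(g)=\sum_{\deg S=\gamma}g(S,S^c)\,m_S,$$
and let $F_\al=\sM_\al(1)=\prod u_p$. We use the following known facts.

The algebra $\C[\cM^\al]$ is a subalgebra of $\C(x)[u^{\pm1}]$, free over
$\C[\A^\al]$. It is closed under the bracket with $\{x_p,u_q\}=\delta_{pq}u_q$ and
$\{x_p,x_q\}=\{u_p,u_q\}=0$ \cite{BFN1,BFN2}. (This is the bracket of \cite{FKMM}
in rescaled coordinates.) The variety $\cM^\al$ has symplectic singularities
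\cite{Be}. Finally, let $\C[Z^\al]$ consist of the elements of $\C[\cM^\al]$ that
are polynomial in $u$. This algebra is generated by the $\sM_\gamma(g)$, see
\cite{W,MW}. Indeed, in the filtration of \cite[\S6]{BFN1} it is the part indexed
by the nonnegative coweights, and each of these is a sum of nested coweights
with entries $0,1$.

The algebra $\C[Z^\al]$ is visibly Poisson. The torus $T$ rescales the $u_p$. We
let affine transformations act on the $x_p$ and fix all $m_{\{p\}}$. This gives
(a).

Split the points into two groups and substitute
$u_p=u'_p\prod_q\psi(p,q)^{-1}$, where $q$ runs through the group not containing
$p$. Then $m_{S_1\sqcup S_2}=m'_{S_1}m'_{S_2}R(S_1,S_2)$. When the two groups are
disjoint, the last factor is invertible and can be absorbed in $g$. This gives
(b).

Let the groups have degrees $\gamma,\beta$, and set $u'_q=0$ in the second group.
Then $\sM_\nu(g)$ goes to zero unless $\nu\le\gamma$. For $\nu\le\gamma$ it goes to the
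function $\sM_\nu(g)$ on $Z^\gamma$, with $\A^\beta$ as the space of parameters. This
defines $\iota$ (cf.\ \cite{MW}). It is finite, because the image of $\iota^*$
together with $\C[\A^\gamma\times\A^\beta]$ generates all functions. Since
$\iota^*\sM_\gamma(g)=F_\gamma g$, it embeds $\cM^\gamma\times\A^\beta$ as a closed
subset of $\{\sM_\gamma(1)\ne0\}$. On this subset $\gamma$ is the largest $\nu$ with
$\sM_\nu(1)\ne0$, so the strata are disjoint. A function on $Z^\al$ vanishing on the
images of all $Z^{\al-\al_i}\times\A^1$ is divisible by every $u_p$, hence by
$F_\al$. So these images cover $\{F_\al=0\}$, and (c) follows by induction.

The map $\iota$ is Poisson, for the zero bracket on $\A^\beta$. Hence Hamiltonian
fields preserve $\{F_\al=0\}$, and the field of $\sM_\gamma(1)$ restricts to the
field of $F_\gamma$ on $\cM^\gamma\times\A^\beta$. We have $\{x_p,F_\gamma\}=F_\gamma$
and $\{u_p,F_\gamma\}=0$. So this field translates $\phi$ with nonzero speed and
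fixes $D$. This gives (d).

\subsection{}
For (e), recall that $\cM^\al$ has finitely many symplectic leaves
\cite[Theorem 2.3]{Kal}. The sheaf $\IC$ is constructible along them, being
invariant under Hamiltonian flows. It suffices to show that $\pi^{-1}(D)$ meets
each leaf in an isotropic subvariety, hence in at most half its dimension.

Symplectic singularities are canonical, so the symplectic form $\Omega$ has a
functorial pull-back along any map from a smooth variety \cite{Ke}. Its
pull-back to a leaf is the symplectic form of the leaf \cite[proof of Theorem
2.5]{Kal}. Take a general line through $D$, with coordinate $\tau$ vanishing at
$D$. By flatness, every component of its preimage dominates it. Let $W$ be a
resolution of such a component. The general fibers of $\pi$ are Lagrangian
tori, so $\Omega\wedge d\tau=0$ on $W$. Near a general point of a component of
$\{\tau=0\}$ write $\tau=v^e$ with $v$ a local coordinate. Then
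$\Omega\wedge dv=0$, so $\Omega$ vanishes on that component. The images of all these
components cover $\cM^\al\cap\pi^{-1}(D)$, and isotropy follows by
functoriality. The second part of (e) concerns $SL_2$ and was proved above.

For (f), let $Q_j(z)=\prod(z-x_p)$, the product over the points of color $j$. Put
$$A^+(z)=\sum_p\frac{Q_i(z)}{z-x_p}\,m_{\{p\}},\qquad
A^-(z)=\sum_p\frac{Q_i(z)}{z-x_p}\,m_{\{p\}^c},$$
where $p$ runs through the points of color $i$. The coefficients of $A^\pm$ lie in
$\C[Z^\al]$. Evaluation at the roots of $Q_i$ shows that
$$A^+A^-\equiv\pm F_\al\prod_{j\ne i}Q_j^{-(\al_i,\al_j)}\pmod{Q_i}.$$
The coefficients of $A^+$ have character $t_i$, which is nontrivial on $T_\al$. So
at a fixed point $A^+=0$, and $Q_i$ divides the product on the right. Comparing
degrees, we get (f).

\subsection{}
It remains to prove (g). Let $\langle\,,\rangle$ be the Euler form of the quiver.
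Put $\deg x_p=2$, and $\deg u_p=\langle\al_i,\al\rangle-\langle\al,\al_i\rangle$ for $p$
of color $i$. Then $\deg m_S=-(\gamma,\al-\gamma)$, where $\gamma=\deg S$. Write
$\gamma=\sum\theta_ia_i\al_i$ with $0\le\theta_i\le1$. We have
$$(\gamma,\al-\gamma)=\sum_ia_i\theta_i(1-\theta_i)(\al,\al_i)
+\frac12\sum_{i\ne j}a_ia_j(\al_i,\al_j)(\theta_i-\theta_j)^2\le0 .$$
So $\C[\cM^\al]$ is nonnegatively graded, and $\deg F_\al=0$.

Translations give $\cM^\al=\A^1\times N$, where $N=\{\sum x_p=0\}$. Hence
$IH^1_c(\cM^\al,\zeta)$ is dual to $H^0(N,\cA)$, where
$\cA=\IC_N\otimes\cL_{\zeta^{-1}}$. The grading contracts $N$ onto a closed affine
subvariety $N_0$ on which all $x_p$ vanish, so $H^0(N,\cA)=H^0(N_0,\cA|_{N_0})$.
Since $|\al|\ge2$, we have $N_0\ne N$, and $\cA|_{N_0}$ lies in negative perverse
degrees. By Artin's vanishing theorem the last group is zero. Proposition
\ref{geom} is proved.

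\section{The weight filtration}

\subsection{}
From now on we treat the two cases together. Let $j:\cM^\al\to Z^\al$ be the
inclusion. Consider the perverse sheaves
$$\cJ^\al=j_!(\IC\otimes\cL_\zeta),\qquad \cF^\al=j_{!*}(\IC\otimes\cL_\zeta),$$
normalized so that $\cF^\al$ has weight $0$. Put $\cG_m^\al=\gr^W_{-m}\cJ^\al$ and
$\cS^\al=\pi_!\cF^\al$. An omitted superscript means the collection over all $\al$.

Put $A\star B=\iota_*(A\boxtimes B)$, and use the same notation for the direct image
under addition of divisors. We identify $\A^\beta$ with $s(\A^\beta)$. The operation
$\star$ commutes with $\pi_!$, $s^*$ and $s^!$. As $\iota$ is finite, $\star$ takes
simple perverse sheaves with supports of dimensions $a$ and $b$ to a sum of
simple perverse sheaves with supports of dimension $a+b$. Symmetric powers $S^m$
of sheaves are taken with respect to $\star$.

Let $\TT=T\times\C^*$, where $\C^*$ is the group of dilations. We make $\TT$ act
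through its $\ell$-th power map. Then $\cJ$ and $\cF$ are equivariant.

If $\beta\in\Lambda$, then all exponents of the functions $t(p,q)$ in
$R(\beta\cdot z,D')$ are divisible by $\ell$. Dividing them by $\ell$ defines an
$\ell$-th root of $R$. These roots are multiplicative in both arguments, and
symmetric when both arguments are of this form. We use them to trivialize the
pull-back of the Kummer local system under $R$ on such loci. The resulting
identifications are compatible with iterated factorization.

\begin{pr}\label{graded}
There are finite-dimensional vector spaces $E_\beta$ and $P_\beta$, for
$0\ne\beta\in\Lambda$, with $\dim E_\beta=\dim P_\beta$ and the following properties.

{\rm(a)} $\cG_m=\cF\star S^m\cE$, where $\cE=\bigoplus E_\beta\otimes\delta_\beta$.

{\rm(b)} $\cS\cong s^!\cF\cong\bigoplus_r\cS_r$, where
$\cS_r=S^r(\bigoplus P_\beta\otimes\delta_\beta[-1])$. In particular $\cS$ is a
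sheaf placed in degree $0$, and $\cS_r[r]$ is its $r$-th perverse cohomology.

{\rm(c)} $E_{a\al_i}$ has dimension $1$ if $a=\ell_i$, and is zero otherwise.

The identifications of $\cG_m$ and of the perverse cohomology of $\cS$ are
compatible with factorization.
\end{pr}

\begin{proof}
By translation invariance, the summand of $\gr^W\cJ^\beta$ supported on
$\Delta_\beta$ has the form $E_\beta\otimes\delta_\beta$. For the moment $E_\beta$ is
graded by weights. The $\ell$-torsion of $T$ acts on $\cJ^\beta$ by a character,
which is trivial only for $\beta\in\Lambda$. It acts trivially on any equivariant
sheaf on the section, because $T$ is connected and fixes the section. So
$E_\beta=0$ for $\beta\notin\Lambda$.

Let $X$ be the support of a simple constituent of $\cJ^\al$. The flows of
Proposition \ref{geom}(d) preserve $\cM^\al$ and are isotopic to the identity.
Locally they preserve $\cJ^\al$ up to isomorphism, and so they preserve $X$.
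Therefore a general point of $X$ is $\iota(\phi,\sum\gamma_kz_k)$, with
$\phi\in\cM^\gamma$ and distinct points $z_k$ outside $\pi(\phi)$. Near this point
$\cJ^\al$ is the external product of $\cF^\gamma|_{\cM^\gamma}$ and the sheaves
$\cJ^{\gamma_k}$. As the point is general, $X$ is locally
$\cM^\gamma\times\prod\Delta_{\gamma_k}$. Factorization and our roots of $R$ now
identify the summands with support $X$ on the two sides of
\begin{equation}\label{allgr}
\gr^W\cJ=\bigoplus_m\cF\star S^m\cE
\end{equation}
over a dense open subset of $X$. Both summands are minimal extensions, so
\eqref{allgr} holds.

The contraction of Proposition \ref{geom}(a) gives $\pi_!\cF\cong s^!\cF$. Hence
$\cS$ is pure of weight $0$, and is a sum of shifted simple perverse sheaves. By
the factorization argument just used, it is the symmetric algebra on its
summands supported on the $\Delta_\beta$, and these occur only for
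$\beta\in\Lambda$. They are sums of sheaves $\delta_\beta[-k]$ with $k\ge1$, because
$\cF$ is a minimal extension.

We claim that the stalks of $\cS^\al$ vanish in positive degrees, and that
$\mathcal H^0\cS^\al=\mathcal H^0\pi_!\cJ^\al$. Let $K$ be the kernel of
$\cJ^\al\to\cF^\al$. By \eqref{allgr} and induction on $\al$, the stalks of
$\pi_!K$ lie in negative degrees. So the claim follows from Proposition
\ref{geom}(e). Thus $k=1$ above, and (b) is proved. The stalk of $\cS^\al$ at
$\al\cdot0$ is the component of degree $\al$ of $S(\bigoplus P_\beta)$. So
Proposition \ref{geom}(e) also gives (c) with $P$ in place of $E$.

The complex $s^*\cF^\beta$ is Verdier dual to the complex conjugate of $\cS^\beta$.
So it is pure of weight $0$, and it contains $\delta_\beta$ exactly $\dim P_\beta$
times, in perverse degree $-1$ and weight $-1$. Apply $s^*$ to \eqref{allgr} and
use $s^*\cJ^\beta=0$. The only terms in which $\delta_\beta$ occurs are
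$s^*\cF^\beta$ and $E_\beta\otimes\delta_\beta$. They must cancel in the Grothendieck
group, weight by weight. Hence $E_\beta\otimes\delta_\beta$ is pure of weight $-1$,
and $\dim E_\beta=\dim P_\beta$. This proves (a) and (c).
\end{proof}

\section{The Laplacian}\label{laplacian}

\subsection{}
Simple summands of $\cG_m$ and $\cG_{m'}$ have different supports if $m\ne m'$.
So the following Lemma applies to the extensions between them.

\begin{lem}\label{ext}
Let $A,B$ be simple perverse sheaves with different supports. Then
$\Ext^1(A,B)=0$ unless one support contains the other. A class in $\Ext^1(A,B)$
is zero if it is zero on an analytic neighborhood of a general point of the
smaller support. If $A,B$ are equivariant for a connected group, then the
equivariant $\Ext^1$ equals the ordinary one.
\end{lem}

\begin{proof}
Let $i$ be the inclusion of the intersection of the supports. Then
$\Ext^1(A,B)=\Ext^1(i^*A,i^!B)$. If the intersection is smaller than both
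supports, then $i^*A$ lies in perverse degrees $\le-1$ and $i^!B$ in degrees $\ge1$,
so the group vanishes. Otherwise it is $\Hom({}^pH^{-1}i^*A,B)$ or
$\Hom(A,{}^pH^1i^!B)$, equivariantly or not. A nonzero map of this kind is
surjective or injective, respectively, so it is nonzero near a general point.
\end{proof}

\subsection{}
Let $j:U\to Y$ be an affine open embedding, $\cA$ a perverse sheaf on $U$ pure of
weight $0$, and $F$ an invertible function on $U$. Put $G_m=\gr^W_{-m}j_!\cA$, and
assume that different $G_m$ have no summands with a common support. The weight
filtration gives connecting maps $d:G_m\to G_{m+1}[1]$ with $d^2=0$.

Let $\cU$ be the logarithmic local system on $\C^*$. It is the nonsplit extension
of $\C$, of weight $0$, by $\C$, of weight $-2$. The sheaf
$j_!(\cA\otimes F^*\cU)$ is an extension of $j_!\cA$ by itself. Its graded piece of
weight $-m$ splits uniquely as $G_m\oplus G_{m-2}$. So its connecting maps are
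$$\begin{pmatrix}d&0\\h&d\end{pmatrix},\qquad h:G_m\to G_{m-1}[1].$$

For an external product of two such data, with the function $F_1F_2$, we have
\begin{equation}\label{leibniz}
d=d_1\boxtimes1+1\boxtimes d_2,\qquad h=h_1\boxtimes1+1\boxtimes h_2 .
\end{equation}
The first formula holds because the weight filtration is the product
filtration. The second holds because $(F_1F_2)^*\cU$ is the Baer sum of
$F_1^*\cU$ and $F_2^*\cU$, and $h$ is additive in Baer sums. For the same reason,
multiplying $F$ by a function invertible on all of $Y$ does not change $h$
locally in the analytic topology.

We apply this to $\cJ^\al$ and $F_\al$. By Lemma \ref{ext}, both $d$ and $h$ are
morphisms in the $\TT$-equivariant derived category. Write
$H^\bullet_\TT(pt)=\C[\ft][\hbar]$, where $\hbar$ is the weight of the coordinate
on $\A^1$, and let $w_\al$ be the weight of $F_\al$. Proposition \ref{geom}(a,b)
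gives
\begin{equation}\label{weight}
w_{\al+\beta}=w_\al+w_\beta+\hbar\,(\al,\beta),\qquad
w_\beta\not\equiv0\pmod\hbar\quad\text{for }\beta\ne0 .
\end{equation}

\begin{pr}\label{lap}
After rescaling $h$ by a nonzero constant independent of $\al$, we have
$dh+hd=w_\al$ on every $\cG^\al_m$.
\end{pr}

\begin{proof}
First take $\C^*\subset\A^1$, the constant sheaf, and the function $\tau^{-1}$, where
$\tau$ is the coordinate. Here $G_0=\C_{\A^1}[1]$ and $G_1=\C_0$. The map $d_0$ is the
restriction to the origin. The map $h_0:\C_0\to\C_{\A^1}[2]$ is a multiple of the
Gysin map. It is nonzero, since it is the extension class of a subobject of the
minimal extension of $\cU[1]$, and the latter has no subobject supported at the
origin.

Let $\TT$ act on this line so that $\tau$ has weight $w_\al$. Then $h_0d_0$ is a
fixed nonzero multiple of the Euler class, say $h_0d_0=-cw_\al$. Now take
$\cM^\al\times\C^*\subset Z^\al\times\A^1$ with the function $F_\al/\tau$. This function
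is invariant, so the corresponding logarithmic extension is an equivariant
perverse sheaf. Hence its connecting maps square to zero equivariantly. By
\eqref{leibniz} and Lemma \ref{ext}, the operators $d\boxtimes1+1\boxtimes d_0$ and
$h\boxtimes1+1\boxtimes h_0$ therefore anticommute in the equivariant category. The
component of this identity from $\cG_m\boxtimes\C_{\A^1}[1]$ to itself reads
$dh+hd=cw_\al$.
\end{proof}

\subsection{}
Among the components of $d$ are maps $\cF\to\cF\star\cE[1]$ and
$\cE\to S^2\cE[1]$. Among those of $h$ are maps $\cF\star\cE\to\cF[1]$ and
$S^2\cE\to\cE[1]$. Define $d^\flat$ and $h^\flat$ on $\bigoplus\cF\star S^m\cE$ by
applying these four maps to the factors in all possible ways.

\begin{lem}\label{derivation}
$d=d^\flat$ and $h=h^\flat$.
\end{lem}

\begin{proof}
We use induction on $\al$. Away from $\pi^{-1}(\Delta_\al)$, the space $Z^\al$ is
locally a product of two smaller zastava spaces. There $d$ and $h$ satisfy
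\eqref{leibniz}, and hence so do $d^\flat$ and $h^\flat$. So the two pairs agree
locally on this open set. The only summand of $\gr^W\cJ^\al$, other than
$\cF^\al$, that can be supported over $\Delta_\al$ is $E_\al\otimes\delta_\al$. By
Lemma \ref{ext} it remains to compare the components to and from this summand.

Those which connect it with $\cF^\al$ or $S^2\cE$ agree by definition. Those which
connect it with $B=\cF^\gamma\star S^2\cE$, $\gamma\ne0$, vanish. Indeed,
$s^!B=\cS^\gamma\star S^2\cE$ lies in positive perverse degrees and has no
constituent $\delta_\al$, so $\Ext^1(\delta_\al,B)=0$. Dually,
$\Ext^1(B,\delta_\al)=0$.
\end{proof}

\subsection{}
We pass to equivariant cohomology with compact supports. Put
$$V_\al=H^\bullet_{c,\TT}(Z^\al,\cF^\al),\qquad V=\bigoplus V_\al,\qquad
E=\bigoplus E_\beta,\qquad\fl=\bigoplus\fl_\beta,\quad\fl_\beta=E_\beta^*.$$
Let $v_k$ and $\xi^k$ be dual homogeneous bases of $\fl$ and $E$. The cohomology of
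$\delta_\beta$ is free on one generator of degree $1$. So the cohomology of $\cG_m$
is $\bigwedge^mE\otimes V$. By Lemma \ref{derivation},
\begin{align*}
d(\omega\otimes\mu)&=\partial\omega\otimes\mu+\sum_k\xi^k\wedge\omega\otimes e_{v_k}\mu,\\
h(\omega\otimes\mu)&=\hbar\,b(\omega)\otimes\mu+\sum_k i_{v_k}\omega\otimes f_{\xi^k}\mu .
\end{align*}
Here $i_v$ is contraction. For $v\in\fl_\beta$ and $\xi\in E_\beta$, the operator $e_v$
maps $V_\al$ to $V_{\al-\beta}$ and $f_\xi$ maps $V_\al$ to $V_{\al+\beta}$. The
derivation $\partial$ extends a map $E\to\bigwedge^2E$, which has constant
coefficients for degree reasons. The operator $b$ vanishes on $\bigwedge^{\le1}E$
and maps $\bigwedge^2E$ to $E$. The factor $\hbar$ appears because a map
$S^2\cE\to\cE[1]$ is a combination of restrictions from $\A^2$ to the diagonal.

The equation $d^2=0$ says that the formula $\partial\xi(v,v')=-\xi([v,v'])$ defines a
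Lie bracket on $\fl$, and that $v\mapsto e_v$ is a representation. Thus $d$ is the
Chevalley--Eilenberg differential. We write $v\cdot\xi$ for the coadjoint action.

\begin{lem}\label{commutator}
Let $v\in\fl_\gamma$ and $\xi\in E_\beta$. There are $v'\in\fl_{\gamma-\beta}$ and
$c\in\C$ such that on every $V_\al$
$$[e_v,f_\xi]=f_{v\cdot\xi}+\xi(v)\bigl(w_\beta+\hbar\,(\al,\beta)\bigr)+\hbar\,e_{v'}+\hbar c.$$
Moreover $c=0$ if $\gamma\ne\beta$ or $\partial\xi=0$.
\end{lem}

\begin{proof}
Let $\mu\in V_\al$. Proposition \ref{lap} applied to $1\otimes\mu$ gives
$\sum f_{\xi^k}e_{v_k}\mu=w_\al\mu$. Applied to $\xi\otimes\mu$ it gives
\begin{multline*}
w_{\al+\beta}\,\xi\otimes\mu=\sum_k\xi^k\otimes[e_{v_k},f_\xi]\mu
+\xi\otimes\sum_kf_{\xi^k}e_{v_k}\mu+\sum_ki_{v_k}\partial\xi\otimes f_{\xi^k}\mu\\
+\hbar\sum_kb(\xi^k\wedge\xi)\otimes e_{v_k}\mu+\hbar\,b(\partial\xi)\otimes\mu .
\end{multline*}
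Pair the first factor with $v$. The third sum becomes $-f_{v\cdot\xi}\mu$, and the
formula follows from \eqref{weight}.
\end{proof}

In particular, for $v\in\fl_\beta$, $\xi\in E_\beta$ and the generator $1\in V_0$,
\begin{equation}\label{pairing}
e_vf_\xi1\equiv\xi(v)\,w_\beta\pmod\hbar .
\end{equation}
So the representation $v\mapsto e_v$ is faithful.

\begin{lem}\label{classical}
The module $V$ is free over $\C[\ft][\hbar]$, and
$V/\hbar V\cong S(E)\otimes\C[\ft]$ with $E$ in degree $2$. Under this isomorphism
$e_v$ is the $\C[\ft]$-linear derivation taking $\xi\in E_\beta$ to
$v\cdot\xi+\xi(v)w_\beta$.
\end{lem}

\begin{proof}
The operators $f_\xi$ are induced by a map of ordinary sheaves
$\cS\star\cE[-1]\to\cS$ on the spaces of divisors, where $T$ acts trivially. For a
connected group, equivariant sheaves form a full subcategory of all sheaves.
Hence $V=H^\bullet_{c,\C^*}(\cS)\otimes\C[\ft]$, and $f_\xi$ acts on the first factor.
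Put $P=\bigoplus P_\beta$. Then $H_c^\bullet(\cS_r)=S^rP$, placed in degree $2r$. So
$V$ is free, and $V/\hbar V=S(P)\otimes\C[\ft]$.

The operator $f_\xi$ has degree $2$. Modulo $\hbar$ it therefore depends only on the
components $\cS_r\star\cE[-1]\to\cS_{r+1}$. For $r=0$ this is a linear map
$\kappa:E\to P$. For any $r$ it is, up to shift, a map of semisimple perverse
sheaves, so it is determined where the $r+1$ points are distinct. There
\eqref{leibniz} shows that it is multiplication by $\kappa(\xi)$.

By \eqref{pairing} the map $\kappa$ is injective, so it is bijective by Proposition
\ref{graded}. The description of $e_v$ now follows from Lemma \ref{commutator} and
$e_v1=0$.
\end{proof}

\subsection{}\label{degeneration}
The weight filtration of $\cJ^\al$ gives a spectral sequence converging to
$IH_c^\bullet(\cM^\al,\zeta)$. Its first page is $\bigoplus_m H^\bullet_c(\cG^\al_m)$,
with the differential $d$. A cocharacter of $\TT$ contracts $Z^\al$ to a point, so
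$H^k_c(\cG^\al_m)$ is pure of weight $k-m$. The differentials preserve weights, so
all the later ones vanish. The same holds equivariantly for any subtorus of
$\TT$. For the trivial subtorus, Lemma \ref{classical} gives
\begin{equation}\label{answer}
IH^k_c(\cM^\al,\zeta)\cong\bigoplus_{m+2r=k}H^m(\fl,S^r\fl^*)_{-\al}.
\end{equation}

\section{The Lie algebra}

\subsection{}
It remains to identify $\fl$ with $\fn_\ell$.

\begin{lem}\label{nilpotent}
For all $\gamma$ and $i$ we have $\fl_{\gamma+n\al_i}=0$ for $n\gg0$.
\end{lem}

\begin{proof}
For $\gamma\in\N\al_i$ this is Proposition \ref{graded}(c). The inequality of
Proposition \ref{geom}(f) is homogeneous. So it is enough to show that $T_\beta$
has a fixed point in $\cM^\beta$ when $\beta$ is the smallest element on its ray with
$\fl_\beta\ne0$.

Let $\Bbbk$ be the fraction field of $H^\bullet_{T_\beta}(pt)$. By
\ref{degeneration}, the localized $T_\beta$-equivariant cohomology with compact
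supports of $\cJ^\beta$ is computed by the component of degree $\beta$ of
$\bigwedge E\otimes S(E)\otimes\Bbbk$. By Lemma \ref{classical} the differential is
$d'+d''$. Here $d'$ is the derivation sending $\xi\in E_\nu\subset S(E)$ to
$w_\nu\xi\in\bigwedge E$, and $d''$ raises the total number of factors by one.

In $\Bbbk$ we have $w_\nu=0$ exactly when $\nu$ is proportional to $\beta$. So the
cohomology of the Koszul differential $d'$ is $\bigwedge E'\otimes S(E')\otimes\Bbbk$,
where $E'$ is the sum of these $E_\nu$. By the choice of $\beta$, its component of
degree $\beta$ is $(E_\beta\oplus E_\beta)\otimes\Bbbk$. All its elements have just one
factor, so $d''$ cancels none of them. Thus the localized cohomology is nonzero,
and the localization theorem provides a fixed point in $\cM^\beta$.
\end{proof}

\subsection{}
By Proposition \ref{graded}(c), we can choose dual generators $y_i\in\fl_{\beta_i}$
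and $\xi_i\in E_{\beta_i}$. For degree reasons $\partial\xi_i=0$ and $v\cdot\xi_i=0$ for
all $v$. Define operators on $V[\hbar^{-1}]$ by
$$\mathbf e_i=e_{y_i},\qquad
\mathbf f_i=-\frac{2f_{\xi_i}}{\hbar\,(\beta_i,\beta_i)},\qquad
\mathbf h_i|_{V_\al}=-\frac{2\bigl(w_{\beta_i}+\hbar\,(\al,\beta_i)\bigr)}{\hbar\,(\beta_i,\beta_i)} .$$
The operator $\operatorname{ad}\mathbf h_i$ acts by
$2(\beta_i,\gamma)/(\beta_i,\beta_i)$ on the operators lowering $\al$ by $\gamma$.
Lemma \ref{commutator} gives
\begin{equation}\label{chevalley}
[\mathbf e_i,\mathbf f_j]=\delta_{ij}\mathbf h_i,\qquad
[\mathbf f_i,\fl_\gamma]\subset\fl_{\gamma-\beta_i}\quad\text{for }\gamma\ne\beta_i,
\end{equation}
where we identify $\fl$ with its faithful image. Hence
$\bigoplus_{\gamma\ne\beta_i}\fl_\gamma$ is a module over the
$\mathfrak{sl}_2$-triple $\mathbf e_i,\mathbf h_i,\mathbf f_i$. By Lemma
\ref{nilpotent} it is a sum of finite-dimensional modules.

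\begin{pr}\label{identify}
There is an isomorphism of graded Lie algebras $\fn_\ell\cong\fl$ taking the
Chevalley generators to the $y_i$.
\end{pr}

\begin{proof}
For $j\ne i$, the vector $y_j$ is a lowest vector of weight
$2(\beta_i,\beta_j)/(\beta_i,\beta_i)$ in a finite-dimensional
$\mathfrak{sl}_2$-module. So the $y_i$ satisfy the Serre relations. By the
Gabber--Kac theorem \cite[Theorem 9.11]{Kac} we obtain a homomorphism
$\fn_\ell\to\fl$. By \eqref{chevalley}, on the non-simple root spaces it intertwines
the negative Chevalley generators of $\fg_\ell$ with the $\mathbf f_i$. So a
homogeneous element of minimal height in its kernel commutes with all the
negative generators, and it is zero by \cite[Lemma 1.5]{Kac}. Thus the
homomorphism is injective.

Suppose that the cokernel is nonzero, and let $\beta$ be a degree of minimal height
in it. For each $i$ the cokernel is a sum of finite-dimensional
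$\mathfrak{sl}_2$-modules, and its component of degree $\beta$ is killed by
$\mathbf f_i$. Hence $(\beta,\al_i)\le0$ for all $i$. By minimality, all commutators
of degree $\beta$ lie in the image of $\fn_\ell$. So $H^1(\fl,\C)_{-\beta}\ne0$, and
\eqref{answer} gives $IH^1_c(\cM^\beta,\zeta)\ne0$. This contradicts Proposition
\ref{geom}(g).
\end{proof}

\subsection{}
Theorem \ref{formula} follows from \eqref{answer} and Proposition \ref{identify}.
As explained in the Introduction, it implies Theorem \ref{duality}. \qed

\begin{proof}[Proof of Corollary \ref{centred}]
Let $N=\sum d_ia_i$. Translations and the diagonal $\C^*\subset T$ identify
$\A^1\times\C^*\times Y^\al$ with the cover of $\cM^\al$ obtained by extracting an
$N$-th root of $F_\al$. So the compactly supported intersection cohomology of this
product is $\bigoplus_{\zeta^N=1}IH_c^\bullet(\cM^\al,\zeta)$. Other roots of unity
contribute nothing, since $\al\in\Lambda$ implies $\ell\mid N$. The factor
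$\A^1\times\C^*$ has Poincar\'e polynomial $t+t^2$ in our normalization.
\end{proof}

\begin{rem}
The summand with indices $m,r$ in Theorem \ref{formula} has weight $2r$. So the
isomorphism of Theorem \ref{duality} holds for each graded piece of the weight
filtration, in the normalization where $\IC$ has weight $0$.
\end{rem}

\begin{rem}
Edge loops must be excluded. For the quiver with one vertex and one loop,
$\cM^\al$ is a symmetric power of $\A^1\times\C^*$. Its twisted cohomology vanishes
for all $\zeta\ne1$ and $\al\ne0$, while its untwisted cohomology does not.
\end{rem}

\end{document}
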